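\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ux}{\underline{x}}

\begin{document}

\title[Smash nilpotence of Heegner cycles]{\bf Specialization to a cusp and the smash nilpotence of Heegner cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
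Voevodsky's nilpotence conjecture is proved for the Heegner cycles on all Kuga--Sato varieties. More generally, it is proved for polynomials in divisors on the fibers of powers of any family of abelian varieties that dominates its moduli space. The product of two Heegner cycles with the same CM field is shown to be algebraically trivial. The method is applied to curves of genus $2$ and $3$ and, with a weaker conclusion, to Shimura curves.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

This paper proves that a large class of homologically trivial cycles, many of them nonzero in the Griffiths group, are nilpotent for the exterior product. Let $\cA\to S$ be a polarized abelian scheme over a smooth connected quasi-projective complex variety. Call it \emph{full} if $S$ dominates the corresponding moduli space of polarized abelian varieties; a family of elliptic curves is full as soon as it is not isotrivial. Let $W$ be any smooth projective compactification of the fiber power $\cA^m$. A \emph{vertical Lefschetz cycle} on $W$ is a linear combination of cycles, each of which is an intersection of divisors on some fiber $A_s^m$, $s\in S$. The best known examples are the Heegner (or CM) cycles on Kuga--Sato varieties.

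A cycle $Z$ on $W$ is \emph{smash nilpotent} if $Z^{\times N}=Z\times\cdots\times Z$ vanishes in $\CH(W^N)$ for some $N$. Voevodsky \cite{Voe} and Voisin \cite{Voi} proved that algebraically trivial cycles have this property, and Voevodsky conjectured that all numerically trivial cycles do. Beyond algebraic equivalence, the known cases include homologically trivial cycles on abelian threefolds (Kahn and Sebastian \cite{KS}), $1$-cycles on varieties dominated by products of curves (Sebastian \cite{Se}), and further varieties with finite-dimensional motive \cite{Ki,La}; see \cite{Ka} for a survey. These results cover the Ceresa cycle and the modified diagonal of a curve.

Heegner cycles are another classical source of elements of the Griffiths group. Schoen \cite{Sch} showed that they span a subspace of infinite dimension on elliptic modular threefolds. This was extended by Besser \cite{Be} to Shimura curves, and by Lilienfeldt \cite{Lil} to higher weights with a fixed CM field. The results just quoted do not reach these cycles. A Heegner cycle lies on an abelian variety, but it is not numerically trivial there, and the motive of the ambient variety is not known in general to be finite-dimensional.

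Our main result (Theorem \ref{main}) is that \emph{if $\cA\to S$ is full, then every numerically trivial vertical Lefschetz cycle on $W$ is smash nilpotent}. For Heegner cycles we prove more (Theorem \ref{heegner}): \emph{if $Z$ and $Z'$ are Heegner cycles on $W$ with the same CM field, then $Z\times Z'$ is algebraically equivalent to zero}. This holds for every non-isotrivial family of elliptic curves, modular or not. Over $\overline{\Q}$, the Bloch--Beilinson conjectures predict that $Z\times Z'$ vanishes in the Chow group. We obtain that prediction modulo algebraic equivalence, and in the Chow group itself for sufficiently long products.

The technique is specialization. In \cite{Elev}, del \'Angel, Doran, Iyer, Kerr, Lewis, M\"uller-Stach and Patel degenerate a cycle to a singular fiber, where it goes up in $K$-theory, in order to show that it is nonzero. Here a degeneration is used to show that a cycle is zero. A Heegner class does not deform to nearby fibers. Its square, however, is a combination of graphs of isogenies, and each of these moves along a curve in $S\times S$ until it reaches a cusp, where the singular fiber has no room for it. The simplest case is described in \S\ref{S2}. The motion is constructed in \S\ref{S3} and the degeneration is studied in \S\ref{S4}, where the vanishing at the cusp is a variant of a computation of Scholl \cite{Sl}.

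In higher dimension the classes that move are the symplectic invariants. A closed-orbit argument and the Nullstellensatz show that there are enough of them; this is carried out in \S\ref{S5}. In \S\ref{S6} we treat powers of curves of genus $2$ and $3$. We also treat Shimura curves, where there is no cusp and we obtain nilpotence only for differences of isogenous CM cycles.

These are cases of Voevodsky's conjecture, and they do not settle it for the varieties $W$. We prove nothing about cycles that dominate a positive-dimensional subvariety of $S$, and we do not show that $Z\times Z'$ is rationally trivial.

All varieties are over $\C$, and all Chow and cohomology groups have rational coefficients. We write $\equiv$ for algebraic equivalence, and $Z\approx Z'$ when $Z-Z'$ is smash nilpotent.

\section{\bf A first view: the fiber square of an elliptic surface}\label{S2}

We recall the facts that will be used throughout, and then explain the idea on a threefold.

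\subsection{Smash nilpotence}
On smooth projective varieties the following hold.
\begin{enumerate}[(N1)]
\item The smash nilpotent cycles form a vector space. They are preserved by correspondences and by exterior product with arbitrary cycles.
\item If $Z\equiv0$ then $Z\approx0$ (\cite[Cor.~3.3]{Voe}, \cite[Lemma 2.3]{Voi}).
\item If $Z^{\times k}\approx0$ for some $k\ge1$, then $Z\approx0$.
\end{enumerate}
Statements (N1) and (N3) are immediate from the definition, using permutations of the factors.

\subsection{Lefschetz classes}\label{lef}
A cohomology class on an abelian variety is \emph{Lefschetz} if it is a polynomial in divisor classes. Homological and numerical equivalence agree on complex abelian varieties \cite{Lie}. So O'Sullivan's theorem \cite{OS} attaches to every algebraic cohomology class $v$ a canonical lift $\tilde v$ in the Chow ring. The map $v\mapsto\tilde v$ is a ring homomorphism, and it commutes with pull-back and push-forward along homomorphisms. The lift of a divisor class is its symmetric representative. Hence a polynomial in divisors with class $v$ is algebraically equivalent to $\tilde v$.

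These lifts vary in families. Let $\pi:\mathcal{X}\to\Sigma$ be an abelian scheme over a smooth connected variety. A section of $R^2\pi_*\Q$ of type $(1,1)$ is a morphism of variations of Hodge structure, so a multiple of it comes from a homomorphism $f:\mathcal{X}\to\mathcal{X}^\vee$ \cite[4.4.3]{De2}. The pull-back of the Poincar\'e bundle by $(1,f)$ is symmetric, and represents a multiple of the section. Therefore:
\begin{equation}\label{spread}
\parbox{0.82\textwidth}{\emph{if $w$ is a polynomial in sections of $R^2\pi_*\Q$ of type $(1,1)$, there is a cycle on $\mathcal{X}$ that restricts to $\tilde w$ on every fiber.}}
\end{equation}

We shall also use the first fundamental theorem of invariant theory. If a symplectic group acts on a sum of copies of its standard representation, then its invariants in the exterior algebra are generated by those of degree two.

\subsection{Heegner cycles and a toy model}\label{toy}
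The group $\mu_2^a\rtimes\mathfrak{S}_a$ acts on the power $E^a$ of an elliptic curve. Let $\varepsilon$ be the character that is the product on $\mu_2^a$ and the sign on $\mathfrak{S}_a$. The associated projector $\pi_\varepsilon$ cuts out $\Sym^aH^1(E)\subset H^a(E^a)$; see \cite{Sl}.

Let $\cE\to S$ be a family of elliptic curves, and let $W$ be a smooth projective compactification of $\cE^{2r}$, with $r\ge1$. Suppose that $E=E_s$ has an endomorphism $\sqrt{-D}$, and let $z$ be the difference of the graphs of $\pm\sqrt{-D}$ in $E^2$. The \emph{Heegner cycle} $Z_s\in\CH(W)$ is the push-forward of $\pi_\varepsilon(z^{\times r})$. The class of $\pi_\varepsilon(z^{\times r})$ on the fiber is a Hodge class in $\Sym^{2r}H^1(E)$. Up to scalars and algebraic equivalence, this is the usual definition.

Take $r=1$. On the basis $\omega^2,\omega\bar\omega,\bar\omega^2$ of $\Sym^2H^1(E,\C)$, the endomorphism $\sqrt{-D}$ acts by $-D,D,-D$. So $1+D^{-1}\sqrt{-D}^{\,*}$ is twice the projector onto the class of $z$. For an isogeny $\alpha:E\to E'$, let $\Gamma_\alpha$ be the canonical cycle on $E^2\times E'^2$ that represents $\Sym^2\alpha^*$. Then
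\[
\Gamma_1+D^{-1}\Gamma_{\sqrt{-D}}\equiv\kappa\,(z\times z)\quad\text{on }E^2\times E^2,\qquad\kappa\in\Q^\times .
\]
The right side exists only because $E$ has complex multiplication, but both terms on the left deform. The first moves along the diagonal of $S\times S$. The second moves along the locus of pairs of fibers related by an isogeny of degree $D$. If the family is not isotrivial, then along both loci the fibers eventually degenerate to polygons. We shall see that both cycles then become algebraically trivial in $W\times W$, so that $Z_s\times Z_s\equiv0$.

\section{\bf Moving cycles along special subvarieties}\label{S3}

In this section we set up the general framework, and show that invariant classes can be moved.

\subsection{Marked fibers}\label{marked}
Fix a full family $\cA\to S$ of relative dimension $g\ge1$, and integers $m\ge1$ and $p\ge0$. Fix also a smooth projective variety $W$ and a cycle $F\in\CH(\cA^m\times W)$ of pure codimension. Its restrictions $F_s$ are correspondences from $A_s^m$ to $W$. If $W$ compactifies $\cA^m$ and $F$ is the graph of the inclusion, then $F_{s*}$ is the push-forward from the fiber.

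The correspondences $F_s$ do not change if we replace $S$ by a finite \'etale cover, or if we enlarge $S$ and extend $F$ by closure. So we may and do assume that $\cA$ is pulled back along a \emph{projective and surjective} morphism
\[
\mu:S\to\cM ,
\]
where $\cM$ is a connected fine moduli space of polarized abelian varieties with level $3$ structure.

Let $(H,\psi)$ be a symplectic $\Q$-vector space of dimension $2g$, and put $G=\mathrm{Sp}(H)$. Let $\fH$ be the Siegel space of complex structures on $H_\R$ polarized by $\psi$. Set
\[
V=\textstyle\bigwedge^{2p}(H^{\oplus m})^\vee=V^G\oplus V',
\]
where $V'$ is the sum of the nontrivial irreducible $G$-submodules.

A \emph{marked fiber} is a pair $x=(s,\beta)$. Here $s\in S$, and $\beta:H\to H_1(A_s,\Q)$ is an isomorphism under which the polarization is a positive multiple of $\psi$. It determines a point $J\in\fH$, and we say that $x$ \emph{lies over} $J$. It also identifies $V$ with $H^{2p}(A_s^m)$. The subspace $D(J)\subset V$ of Lefschetz classes depends only on $J$.

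Let $\ux=(x_1,\dots,x_k)$ be marked fibers lying over the same $J$. Then $V^{\otimes k}$ is a K\"unneth summand of the cohomology of $\prod_iA_{s_i}^m$. For a Lefschetz class $w\in V^{\otimes k}$ put
\[
\varphi_{\ux}(w)=(F_{s_1}\times\cdots\times F_{s_k})_*\tilde w\in\CH(W^k).
\]
This is linear in $w$. For $v_i\in D(J)$ we have
\begin{equation}\label{prod}
\varphi_{\ux}(v_1\otimes\cdots\otimes v_k)=\varphi_{x_1}(v_1)\times\cdots\times\varphi_{x_k}(v_k).
\end{equation}
If $t\in G(\Q)$ commutes with $J$, then $xt=(s,\beta t)$ again lies over $J$. For such $t_1,\dots,t_k$ the definitions give
\begin{equation}\label{twist}
\varphi_{(x_1t_1,\dots,x_kt_k)}(w)=\varphi_{\ux}\big((t_1\otimes\cdots\otimes t_k)w\big).
\end{equation}

\subsection{Transport}\label{trans}
We use three kinds of pairs $(G',X')$, where $G'\subset G$ is a semisimple $\Q$-subgroup and $X'\subset\fH$ is an orbit of $G'(\R)^\circ$.
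\begin{enumerate}[(a)]
\item The pair $(G,\fH)$ itself.
\item \emph{Modular curves.} Write $(H,\psi)=(\Q^2,\det)\otimes(H_0,q)$ with $q$ positive definite. Take $G'=\SL_2$, and let $X'$ be the set of complex structures $j\otimes1$ in $\fH$.
\item For $J\in\fH$, let $G'$ be the derived group of the Mumford--Tate group of $J$, and let $X'$ be the orbit of $J$. This $X'$ contains a CM point \cite{Mu}.
\end{enumerate}
Call $w\in V^{\otimes k}$ \emph{flat on} $X'$ if it is a polynomial in $G'$-invariant classes of degree two that have type $(1,1)$ on $X'$. In cases (a) and (b), every $G'$-invariant tensor is flat, by the first fundamental theorem. In case (c), every class that is Lefschetz at $J$ is flat.

Let $\ux$ lie over $J\in X'$, and put $\Lambda_i=\beta_i^{-1}H_1(A_{s_i},\Z)$. Choose a torsion-free arithmetic subgroup $\Gamma'\subset G'(\Q)\cap G'(\R)^\circ$ that preserves each $\Lambda_i$ and acts trivially on $\Lambda_i/3\Lambda_i$. In case (b), we also take $\Gamma'\subset\Gamma(3)$. By the theorems of Baily--Borel and Borel, $\Sigma=\Gamma'\backslash X'$ is a smooth connected quasi-projective variety, and the tori $H_\R/\Lambda_i$ form abelian schemes over it. They are classified by a morphism $\Sigma\to\cM^k$ that sends $J$ to $(\mu(s_1),\dots,\mu(s_k))$. Let $B$ be the connected component of
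\[
\Sigma\times_{\cM^k}S^k
\]
that contains $(J,s_1,\dots,s_k)$.

\begin{lemma}\label{surj}
The map $B\to\Sigma$ is surjective.
\end{lemma}

\begin{proof}
Let $S\to S'\to\cM$ be the Stein factorization of $\mu$. The map $S'^k\to\cM^k$ is finite and surjective, with irreducible source and normal target. It is therefore universally open \cite[14.4.4]{EGA}. So every connected component of $\Sigma\times_{\cM^k}S'^k$ has open and closed image in $\Sigma$, and maps onto $\Sigma$. Since $S^k\to S'^k$ is proper with nonempty connected fibers, $B$ is the full preimage of one such component.
\end{proof}

\begin{prop}\label{transport}
For every $J'\in X'$ there is a tuple $\ux'$ of marked fibers over $J'$ such that $\varphi_{\ux'}(w)\equiv\varphi_{\ux}(w)$ for all $w$ flat on $X'$.
\end{prop}

\begin{proof}
By \eqref{spread}, the lifts $\tilde w$ are the fibers of a cycle on the abelian scheme over $\Sigma$. For $b=(\sigma,s_1',\dots,s_k')\in B$, apply $F_{s_1'}\times\cdots\times F_{s_k'}$ to the fiber of this cycle at $\sigma$. This gives a class $\varphi_b(w)\in\CH(W^k)$.

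Let $C\to B$ be a morphism from a smooth connected curve. Pull the cycle and $F$ back to $C$, and compose them. We obtain a cycle on $C\times W^k$ whose fibers are the $\varphi_b(w)$ \cite[\S10.1]{Fu}. As $B$ is connected, all the $\varphi_b(w)$ are algebraically equivalent. By Lemma \ref{surj}, some $b\in B$ lies over the image of $J'$. The point $J'$ then marks the fibers at $s_1',\dots,s_k'$, and $\varphi_b(w)=\varphi_{\ux'}(w)$.
\end{proof}

\section{\bf Degeneration at a cusp}\label{S4}

We now follow the moving cycles to the boundary of a modular curve, and deduce the result on Heegner cycles.

\subsection{The singular fiber}
Let $C^+$ be a smooth connected curve, let $c\in C^+$, and put $C=C^+\setminus\{c\}$. Let $\cE\to C$ be a family of elliptic curves with reduction of type $I_n$ at $c$, where $n\ge3$, and suppose that $\cE[n]$ is constant. For $a\ge1$ the group
\[
\fG=(\cE[n]\rtimes\mu_2)^a\rtimes\mathfrak{S}_a
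\]
acts on $\cE^a$. Extend $\varepsilon$ trivially on the translations, and again write $\pi_\varepsilon$ for its projector. Translations act trivially modulo algebraic equivalence, so on a smooth fiber this is the projector of \S\ref{toy}.

\begin{lemma}\label{cusp}
Let $X$ and $X'$ be smooth and projective, and let $\zeta\in\CH(\cE^a\times X)$ and $\Theta\in\CH(\cE^a\times X')$. For every $b\in C$, the cycle
\[
\mathrm{pr}_{X'\times X\,*}\big(\Theta_b\cdot\pi_\varepsilon\zeta_b\big)\in\CH(X'\times X)
\]
is algebraically trivial. Here the product is taken on $E_b^a\times X'\times X$.
\end{lemma}

\begin{proof}
We first construct a model, a variant of Deligne's desingularization \cite{De1}. Let $\bar\cE\to C^+$ be the minimal regular model, whose fiber at $c$ is an $n$-gon. Its fiber power $\bar\cE^a$ is a toroidal embedding without self-intersection, with local equations $x_1y_1=\cdots=x_ly_l=t$. The strata of its special fiber are products of nodes and copies of $\mathbb{G}_m$. They correspond to the open cells of the decomposition of $(\R/n\Z)^a$ into unit cubes. The group $\cE[n]$ surjects onto the group of components $\Z/n\Z$. So $\fG$ acts on $(\R/n\Z)^a$ through all signed permutations and all integral translations.

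Subdivide the cubes barycentrically, that is, along the walls
\begin{equation}\label{walls}
2u_i\in\Z,\qquad u_i-u_j\in\Z,\qquad u_i+u_j\in\Z .
\end{equation}
Up to symmetry, the cone over a maximal simplex is generated in $\Z^a\oplus\Z$ by $(0;1)$ and the vectors $(e_1+\cdots+e_l;2)$ for $1\le l\le a$. These form a basis. By \cite[Ch.~II]{KKMS}, the subdivision defines a smooth variety $\cW$, proper over $C^+$ and equal to $\cE^a$ over $C$, on which $\fG$ acts. Its special fiber $Y$ is connected, and is the disjoint union of tori $O_\tau$ of dimension $a-\dim\tau$, one for each open cell $\tau$.

We claim that $\pi_\varepsilon$ kills $\CH_*(Y\times X)$ modulo algebraic equivalence. The strata are open in affine spaces, so this group is spanned by products $[\overline{O}_\tau]\times\alpha$. Suppose that $\dim\tau<a$. Then $\tau$ lies in a wall \eqref{walls}, and the reflection in that wall is induced by some $\sigma\in\fG$. Up to translations, $\sigma$ is an inversion, a transposition, or a transposition composed with two inversions. In each case $\varepsilon(\sigma)=-1$. Since $\sigma$ preserves $O_\tau$, we get $\pi_\varepsilon[\overline{O}_\tau]=0$. If $\dim\tau=a$, then $O_\tau$ is a point, and $\pi_\varepsilon[O_\tau]$ is a zero-cycle of degree zero on the connected variety $Y$. This proves the claim.

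Extend $\zeta$ and $\Theta$ to $\cW\times X$ and $\cW\times X'$. Since $\cW$ is smooth, and proper over $C^+$, we may form
\[
\Xi=\mathrm{pr}_*(\Theta\cdot\pi_\varepsilon\zeta)\in\CH(C^+\times X'\times X).
\]
Gysin restriction to a point of $C^+$ commutes with proper push-forward and with refined intersection products \cite[Chs.~6 and 8]{Fu}. So $\Xi_b$ is the cycle in the statement. In the same way, $\Xi_c$ is obtained from $\pi_\varepsilon\zeta_c\in\CH_*(Y\times X)$ by intersecting with $\Theta$ and pushing forward. By the claim, $\Xi_b\equiv\Xi_c\equiv0$.
\end{proof}

\subsection{Invariant tensors on a modular curve}
Return to the setting of \S\ref{marked}. Let $(\SL_2,X')$ be a modular curve, and let $\rho:V\to V^{\SL_2}$ be the equivariant projection.

\begin{prop}\label{inv}
Let $\ux$ lie over a point of $X'$, and let $w\in(V^{\otimes k})^{\SL_2}$. Then $\varphi_{\ux}(w)\equiv\varphi_{\ux}(\rho^{\otimes k}w)$.
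\end{prop}

\begin{proof}
We have $1-\rho^{\otimes k}=\sum_i\rho^{\otimes(i-1)}\otimes(1-\rho)\otimes1^{\otimes(k-i)}$, and $1-\rho$ is a sum of equivariant projectors onto nontrivial irreducible submodules. After reordering the factors, it is therefore enough to show that $\varphi_{\ux}(w)\equiv0$ when
\[
w\in(U\otimes V^{\otimes(k-1)})^{\SL_2},\qquad V\supset U\cong\Sym^a,\quad a>0 .
\]
Note that $a$ is even, because $-1$ acts trivially on $V$.

Take $B\to\Sigma$ as in \S\ref{trans}. By Lemma \ref{surj} there is a smooth connected curve $C\to B$ that dominates $\Sigma$. Let $\cE\to C$ be the pull-back of the universal elliptic curve of $\Sigma$. At a point $c$ of the completion of $C$ lying over a cusp, $\cE$ has type $I_n$ with $3\mid n$. Adjoining the $n$-torsion gives a cover that is unramified at $c$, by Tate's uniformization. So we may assume that $\cE[n]$ is constant. Let $\cA_1,\dots,\cA_k$ be the $k$ abelian schemes over $C$.

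Choose an isomorphism of $U$ with $\Sym^aH^1(E)\subset H^a(E^a)$. It carries $w$ to an invariant class
\[
w^\flat\in H^a(E^a)\otimes V^{\otimes(k-1)}.
\]
By Poincar\'e duality, there is an invariant class $\theta\in H^a(E^a)\otimes V$ which, as a correspondence, induces the inverse isomorphism on $\Sym^aH^1(E)$. By the first fundamental theorem and \eqref{spread}, the lifts of $w^\flat$ and $\theta$ are the fibers of cycles on
\[
\cE^a\times_C\cA_2^m\times_C\cdots\times_C\cA_k^m\qquad\text{and}\qquad\cE^a\times_C\cA_1^m .
\]
On a fiber, the composite of $\tilde\theta$ with $\pi_\varepsilon\widetilde{w^\flat}$ is algebraically equivalent to $\tilde w$, by \S\ref{lef}.

Apply $F$ in each factor $\cA_i^m$. This gives cycles $\zeta\in\CH(\cE^a\times W^{k-1})$ and $\Theta\in\CH(\cE^a\times W)$ with
\[
\mathrm{pr}_*(\Theta_b\cdot\pi_\varepsilon\zeta_b)\equiv\varphi_b(w)\equiv\varphi_{\ux}(w)\qquad(b\in C).
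\]
The second equivalence comes from the proof of Proposition \ref{transport}. The left side is algebraically trivial by Lemma \ref{cusp}.
\end{proof}

\subsection{The square of a Heegner cycle}
Now let $J=j\otimes1\in X'$ be a CM point. The stabilizer of $j$ in $\SL_2$ is the norm-one torus $T$ of an imaginary quadratic field. The Hodge classes at $J$ form the space $V^T$. They are Lefschetz, since the $T$-invariants of the exterior algebra are generated in degree two. The group $T(\Q)$ is Zariski dense in $T$, so the projection $\pi:V\to V^T$ is a finite combination
\begin{equation}\label{proj}
\pi=\sum_\nu c_\nu t_\nu,\qquad c_\nu\in\Q,\quad t_\nu\in T(\Q).
\end{equation}

\begin{prop}\label{square}
Let $x$ and $x'$ lie over $J$.
\begin{enumerate}[(i)]
\item If $v,v'\in V^T$ lie in the $\Sym^a$-isotypic part of $V$, with $a>0$, then $\varphi_x(v)\times\varphi_{x'}(v')\equiv0$.
\item For every $v\in V^T$ we have $\varphi_x(v)\approx\varphi_x(\rho v)$.
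\end{enumerate}
\end{prop}

\begin{proof}
(i) We may assume that $v$ and $v'$ are nonzero. The $T$-invariants of $\Sym^a$ form a line, so $v$ and $v'$ generate irreducible submodules $U,U'\cong\Sym^a$. Let $w$ be a nonzero invariant in $U\otimes U'$. It is a perfect pairing, so $(\pi\otimes1)w=\kappa\,v\otimes v'$ with $\kappa\ne0$. By \eqref{prod}, \eqref{twist} and \eqref{proj},
\[
\kappa\,\varphi_x(v)\times\varphi_{x'}(v')=\sum_\nu c_\nu\,\varphi_{(xt_\nu,\,x')}(w).
\]
Since $\rho^{\otimes2}w=0$, every term on the right is algebraically trivial by Proposition \ref{inv}.

(ii) Decompose $v-\rho v$ into isotypic components, and apply (i) to each with $x'=x$ and $v'=v$. Then use (N1)--(N3).
\end{proof}

Take $g=1$, $m=2r$ and $p=r$. Two elliptic curves with the same CM field are isogenous, so they admit markings over the same $J$. We have proved:

\begin{thm}\label{heegner}
Let $\cE\to S$ be a non-isotrivial family of elliptic curves, let $r\ge1$, and let $W$ be a smooth projective compactification of $\cE^{2r}$. If $E_s$ and $E_{s'}$ have complex multiplication by the same field, then $Z_s\times Z_{s'}\equiv0$ on $W\times W$. In particular, every linear combination of Heegner cycles, with arbitrary CM fields, is smash nilpotent.
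\end{thm}

\begin{cor}
For every finite-dimensional space of such combinations there is an $N$ such that all exterior products of $N$ of its elements vanish in $\CH(W^N)$.
\end{cor}

\begin{proof}
A long enough product of basis elements contains one of them many times.
\end{proof}

\begin{rem}
For the Kuga--Sato varieties considered in \cite{Lil}, the Heegner cycles attached to one field span an infinite-dimensional subspace of the Griffiths group. By Theorem \ref{heegner}, the exterior product into the Griffiths group of $W\times W$ vanishes identically on that subspace. So the exponent $2$ in the theorem cannot be lowered.
\end{rem}

\section{\bf Abelian varieties of any dimension}\label{S5}

We keep the setting of \S\ref{marked}, and show that $\varphi_x(v)\approx0$ whenever $v\in V'$ is Lefschetz. We first do this at one special point, then for invariant tensors, and then at an arbitrary CM point.

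\subsection{A power of an elliptic curve}
Fix a modular curve $(\SL_2,X')$. Let $j_0\in\SL_2(\Q)$ be a rational complex structure with $J_0=j_0\otimes1\in X'$, and let $T_0\subset\SL_2$ be the corresponding torus. Let $K_0$ be the centralizer of $J_0$ in $G$. Then $K_0(\R)\cong U(g)$, and $T_0$ is the center of $K_0$.

\begin{lemma}\label{base}
If $x$ lies over $J_0$ and $v\in V'\cap V^{T_0}$, then $\varphi_x(v)\approx0$.
\end{lemma}

\begin{proof}
Let $\pi_0:V\to V^{T_0}$ be the projection. Define a linear map
\[
\lambda:V\to\CH(W)/\!\approx,\qquad\lambda(v)=\varphi_x(\pi_0v).
\]
For $u\in K_0(\Q)$, the conjugate $(u\SL_2u^{-1},uX')$ is another modular curve through $J_0$, with the same torus $T_0$. Let $\rho_u$ be the projection onto the invariants of $u\SL_2u^{-1}$. Then $\rho_u\pi_0=\rho_u=\pi_0\rho_u$, so Proposition \ref{square}(ii) gives $\lambda=\lambda\rho_u$.

The set $\mathfrak{l}=\{\xi\in\mathfrak{g}:\lambda\circ\xi=0\}$ is a Lie subalgebra of $\mathfrak{g}=\mathrm{Lie}\,G$. We have just seen that it contains $\mathrm{Ad}(u)\mathfrak{sl}_2$ for every $u\in K_0(\Q)$. Write $\mathfrak{g}_\R=\mathfrak{k}\oplus\mathfrak{p}$ for the Cartan decomposition at $J_0$. Since $K_0(\Q)$ is Zariski dense in $K_0$, the real span of these subalgebras is stable under $U(g)$. It meets $\mathfrak{p}$, which is an irreducible real $U(g)$-module, so it contains $\mathfrak{p}$. As $[\mathfrak{p},\mathfrak{p}]=\mathfrak{k}$, we get $\mathfrak{l}=\mathfrak{g}$. Thus $\lambda$ vanishes on $\mathfrak{g}V=V'$.
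\end{proof}

\begin{prop}\label{allinv}
Let $k\ge1$, and let $\ux$ lie over any point of $\fH$. Then $\varphi_{\ux}(w)\approx0$ for all $w\in(V'^{\otimes k})^G$.
\end{prop}

\begin{proof}
By Proposition \ref{transport} for $(G,\fH)$, we may assume that $\ux$ lies over $J_0$. By Proposition \ref{inv}, we may then replace $w$ by $\rho^{\otimes k}w$. This is a sum of tensors $v_1\otimes\cdots\otimes v_k$ with $v_i\in V'^{\,\SL_2}\subset V'\cap V^{T_0}$. Now apply \eqref{prod}, Lemma \ref{base} and (N1).
\end{proof}

\subsection{CM points}
Let $J\in\fH$ be a CM point. The center $L$ of its endomorphism algebra is a product of CM fields, and $J\in L\otimes\R$. Let $T\subset G$ be the torus $\{l\in L: l\bar l=1\}$, and let $K$ be its centralizer in $G$. Decompose $H_\C=\bigoplus_\sigma H_\sigma$ according to the homomorphisms $\sigma:L\to\C$. The form $\psi$ pairs $H_\sigma$ with $H_{\bar\sigma}$. Taking one $\sigma$ from each conjugate pair, we have
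\[
K_\C=\prod_\sigma\mathrm{GL}(H_\sigma),\qquad K_\C/T_\C=\prod_\sigma\mathrm{PGL}(H_\sigma).
\]
Elements of $K(\Q)$ commute with $J$, and $K(\Q)$ is Zariski dense in $K$.

We have $D(J)=V^T$. Indeed, every divisor class on a power of the abelian variety is obtained from the polarization and an endomorphism, and so is fixed by $T$. Conversely, the weights of $T$ on $H_\C$ are a basis of its character group and their inverses. So its invariants are generated in degree two, and those of degree two are Hodge classes because the Hodge circle lies in $T(\R)$. As in \eqref{proj}, the projection $\pi:V\to V^T$ is a rational combination of elements of $T(\Q)$.

\begin{prop}\label{cm}
If $x$ lies over $J$, then $\varphi_x(v)\approx0$ for all $v\in D':=V'\cap V^T$.
\end{prop}

\begin{proof}
Let $I_k\subset D'^{\otimes k}$ be the space of tensors $w$ with $\varphi_{(x,\dots,x)}(w)\approx0$. By \eqref{prod} and (N1), $I_k$ is stable under permutations, and $I_k\otimes D'\subset I_{k+1}$. So the images of the $I_k$ for $k\geq 1$ form a homogeneous ideal $\mathfrak{a}\subset\Sym(D')$. If $v^k\in\mathfrak{a}$, then symmetrizing a preimage gives $v^{\otimes k}\in I_k$, and so $\varphi_x(v)\approx0$ by (N3). By the Nullstellensatz, it is enough to show that the only zero of $\mathfrak{a}$ in $(D'_\C)^\vee$ is the origin.

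Let $z_1,\dots,z_k\in K(\Q)$ and $w\in(V'^{\otimes k})^G$. Each $\pi z_i$ is a combination of elements of $K(\Q)$. Hence \eqref{twist} and Proposition \ref{allinv} give
\begin{equation}\label{rel}
(\pi z_1\otimes\cdots\otimes\pi z_k)\,w\in I_k .
\end{equation}

Suppose that $\ell\ne0$ is a zero of $\mathfrak{a}$. Let $U\subset(V'_\C)^\vee$ be the span of the linear forms $\ell\circ\pi\circ z$ with $z\in K(\Q)$. This is a nonzero $K_\C$-submodule on which $T$ acts trivially. By \eqref{rel}, every invariant $w$ vanishes on $U^{\otimes k}$. Therefore every homogeneous $G_\C$-invariant polynomial of positive degree on $(V'_\C)^\vee$ vanishes on $U$.

On the other hand, $U$ is a representation of the adjoint group $K_\C/T_\C$, so zero is one of its weights. Thus some $u\in U\setminus\{0\}$ is fixed by a maximal torus of $K_\C$, which is also a maximal torus of $G_\C$. Choose a Hermitian norm invariant under a compact form of $G_\C$ adapted to this torus. The Cartan subalgebra kills $u$, and the root vectors send $u$ to other weight spaces. So $\mathfrak{g}_\C u$ is orthogonal to $u$. By the theorem of Kempf and Ness \cite{KN}, the orbit of $u$ is closed. Some invariant polynomial then separates it from the origin, which is a contradiction.
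\end{proof}

\subsection{The general case}

\begin{thm}\label{main}
Let $\cA\to S$ be a full family, and let $m\ge1$.
\begin{enumerate}[(i)]
\item Let $W$ be smooth and projective, and let $F\in\CH(\cA^m\times W)$ have pure codimension. Let $v\in H^{2p}(A_s^m)$ be a Lefschetz class whose component invariant under the symplectic group of $H_1(A_s)$ is zero. Then $F_{s*}\tilde v$ is smash nilpotent.
\item Let $W$ be a smooth projective compactification of $\cA^m$. A vertical Lefschetz cycle on $W$ is smash nilpotent if and only if it is numerically trivial.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Choose a marking $x$ of $A_s$, lying over $J$. The class $v$ is flat on the domain $X'$ of \S\ref{trans}(c), and $X'$ contains a CM point $J'$. By Proposition \ref{transport}, $\varphi_x(v)\equiv\varphi_{x'}(v)$ for some $x'$ over $J'$. Now apply Proposition \ref{cm}.

(ii) Smash nilpotent cycles are numerically trivial. Conversely, let $Z$ be a numerically trivial vertical Lefschetz cycle, which we may take of pure codimension. By \S\ref{lef}, $Z\equiv\sum_i\varphi_{x_i}(v_i)$, where $F$ is the graph of the inclusion and the markings preserve the symplectic forms.

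By the first fundamental theorem and \eqref{spread}, each $u\in V^G$ comes from a cycle on $\cA^m$ that restricts to $\tilde u$ on every fiber. In particular $u$ is Lefschetz, and $\varphi_x(u)$ is independent of such $x$ modulo algebraic equivalence. So (i) gives
\[
Z\approx\varphi_x(u),
\]
where $u$ is the sum of the invariant components of the $v_i$.

Let $u'$ be an invariant class of complementary degree on the fiber. It also comes from a cycle on $\cA^m$. The closure of that cycle in $W$ meets $\varphi_x(u)$ with intersection number $\int uu'$, and this is zero because $\varphi_x(u)$ is numerically trivial. The Poincar\'e pairing is perfect on invariants, since $G$ is reductive. Hence $u=0$ and $Z\approx0$.
\end{proof}

\begin{rem}
For $g=1$ and $m=2$, part (ii) applies to all $1$-cycles supported on smooth fibers, in any smooth projective model of the fiber square of a non-isotrivial elliptic surface. Fullness is what guarantees Lemma \ref{surj}. The argument does not apply to the fiber product of two unrelated elliptic surfaces.
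\end{rem}

\section{\bf Applications to curves of low genus and to Shimura curves}\label{S6}

\subsection{Curves of genus $2$ and $3$}
Here Theorem \ref{main} can be combined with the nilpotence of the Ceresa cycle.

\begin{cor}
Let $\mathcal{C}\to S$ be a smooth projective family of curves of genus $g\in\{2,3\}$ that dominates the moduli space of curves. Let $W$ be a smooth projective compactification of the fiber power $\mathcal{C}^n$. Let $Z$ be a linear combination of intersections of divisors on fibers $C_s^n$. If $Z$ is numerically trivial on $W$, then it is smash nilpotent.
\end{cor}

\begin{proof}
The family of Jacobians $\cA\to S$ is full. Let $f:\mathcal{C}^n\to\cA^n$ be induced by $P\mapsto(2g-2)P-K_C$, and let $F\subset\cA^n\times W$ be the transpose of its graph. On each fiber, $f^*$ is surjective on cohomology and on rational N\'eron--Severi groups. As in the proof of Theorem \ref{main}(ii), $Z$ is therefore smash equivalent to the push-forward of $f^*\tilde u$ from one fiber, for an invariant class $u$. The invariants of $H^*(C_s^n)$ are all of the form $f^*u'$, and these extend to cycles on $W$. Pairing with them shows that $f^*u=0$ in cohomology.

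It remains to see that $f^*\tilde u\approx0$ on $C_s^n$. By \cite{KS} for $g=3$, and by (N2) for $g=2$, the push-forward of $[C_s]$ to $A_s$ is smash equivalent to the canonical lift of its class. So $f_*f^*\tilde u=\tilde u\cdot f_*[C_s^n]$ is smash equivalent to the lift of $f_*f^*u=0$.

Finally, $f_*$ has a left inverse given by a correspondence. For $n=1$, it has one modulo homological equivalence, by the semisimplicity of the numerical motives of curves and abelian varieties. This can be corrected to a true left inverse, because homologically trivial self-correspondences of a curve are nilpotent \cite{Ki}. The general case follows by taking products, and we conclude by (N1).
\end{proof}

\subsection{Shimura curves}
Let $\mathbf{B}$ be an indefinite division quaternion algebra over $\Q$, with a maximal order $\mathcal{O}$. Let $\Gamma(N)$ be the group of elements of norm one in $1+N\mathcal{O}$, and fix $\Gamma=\Gamma(N)$ with $N\ge3$. Let $\cA\to\Gamma\backslash\fH_1$ be the family of abelian surfaces with multiplication by $\mathcal{O}$, where $\fH_1$ is the upper half plane. Put $W=\cA^m$.

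The group $\mathbf{B}^\times$ acts on the cohomology $H^{2p}$ of a fiber, and we normalize the action so that $\Q^\times$ acts trivially. Fix a nontrivial irreducible submodule $U$. Over $\C$ it is $\Sym^a$ with $a>0$ even. For $\tau\in\fH_1$, write $\varphi_\tau(v)$ for the push-forward of $\tilde v$ from the fiber at $\tau$, and use similar notation on $W\times W$.

At a CM point $\tau$, the Hodge classes in $U$ form a line $\Q v_\tau$, and they are Lefschetz. For $\gamma$ in the group $\mathbf{B}^\times_+$ of elements of positive norm, put
\[
Z_{\tau,\gamma}=\varphi_{\gamma\tau}(\gamma v_\tau)\in\CH(W).
\]
These are CM cycles of the kind studied in \cite{Be}.

\begin{thm}\label{shim}
There is a class $e\in\CH(W\times W)$, depending only on $U$, with the following property. For every CM point $\tau$ there is $\kappa_\tau\in\Q^\times$ such that
\[
\kappa_\tau\,Z_{\tau,\gamma}\times Z_{\tau,\gamma'}\equiv e\qquad\text{for all }\gamma,\gamma'\in\mathbf{B}^\times_+ .
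\]
In particular, $Z_{\tau,\gamma}-Z_{\tau,\gamma'}$ has algebraically trivial square, and so is smash nilpotent.
\end{thm}

\begin{proof}
Let $w$ be a nonzero invariant in $U\otimes U$. For $\gamma\in\mathbf{B}^\times_+$, let $c(\gamma)$ be the class modulo algebraic equivalence of
\[
\varphi_{(\gamma\tau,\tau)}\big((\gamma\otimes1)w\big).
\]
By the first fundamental theorem and \eqref{spread}, these cycles form a family over the curve $(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\fH_1$. So $c(\gamma)$ is independent of $\tau$. Since $w$ is invariant, it follows that $c(\gamma)$ depends only on $\Gamma\gamma\Gamma$. We claim that $c$ is constant.

Fix $\gamma$ and an imaginary quadratic subfield $L\subset\mathbf{B}$. Computing at the fixed point of $L^\times$, we see that $P(t)=c(\gamma t)$ is a regular function on the torus $L^\times/\Q^\times$, with values in a finite-dimensional space. Choose a multiple $M$ of $N$ and of the discriminant of $\mathbf{B}$ with $\gamma\Gamma(M)\gamma^{-1}\subset\Gamma$. Then $c(\gamma y)$ depends only on $\Gamma(M)y\Gamma(M)$.

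Let $t_1,t_2\in L\cap(1+M\mathcal{O})$ have coprime norms. The elements $t_1t_2$ and $t_1\bar t_2$ have the same norm, and both lie in $1+M\mathcal{O}$. At a prime not dividing $M$ they have the same elementary divisors, because one of $t_1,t_2$ is a unit there and $\bar t_2$ is the adjugate of $t_2$. So at every prime they lie in the same double coset for the closure of $\Gamma(M)$. By strong approximation they lie in the same double coset for $\Gamma(M)$. Hence
\[
P(t_1t_2)=P(t_1\bar t_2).
\]
Such pairs $(t_1,t_2)$ are Zariski dense. So $P$ is invariant under all $t_2/\bar t_2$, and is therefore constant.

We have shown that $c(\gamma t)=c(\gamma)$ for every elliptic element $t\in\mathbf{B}^\times_+$. These elements generate $\mathbf{B}^\times_+$. Indeed, the elliptic elements form a symmetric open subset of the connected group $\mathrm{GL}_2(\R)^+$, in which $\mathbf{B}^\times_+$ is dense. This proves the claim, and we let $e$ represent the value of $c$.

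Now let $\tau$ be a CM point, and write the projection of $U$ onto $\Q v_\tau$ as in \eqref{proj}. Applying it to $v_\tau$ shows that $\sum c_\nu=1$. Define $\kappa_\tau$ by $(\pi\otimes1)w=\kappa_\tau\,v_\tau\otimes v_\tau$. Then
\[
\kappa_\tau\,Z_{\tau,\gamma}\times Z_{\tau,1}\equiv\sum_\nu c_\nu\,c(\gamma t_\nu)\equiv e .
\]
Replacing $(\tau,v_\tau)$ by $(\gamma'\tau,\gamma'v_\tau)$ does not change $\kappa_\tau$, and gives the general case.
\end{proof}

\begin{rem}
By Theorem \ref{shim}, either all the cycles $Z_{\tau,\gamma}$ attached to $U$ are smash nilpotent or none is, according to whether $e$ is. On a modular curve, Lemma \ref{cusp} shows that $e\equiv0$. We do not know how to prove this without a cusp.
\end{rem}

\end{document}
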